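\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\vp}{\varphi}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
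\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fcs}{\mathfrak{cs}}
\newcommand{\pd}{\partial}
\newcommand{\wom}{\widehat{\omega}}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\grad}{grad}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title[Unbounded energy and homoclinic orbits]{Seiberg--Witten solutions with unbounded energy\\ and homoclinic orbits of generic\\ volume-preserving flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smooth volume-preserving vector fields without zeros on an arbitrary closed 3-manifold. Our first main result is that, for a $C^\infty$-generic field, every hyperbolic periodic orbit has transverse homoclinic orbits in all its branches. Our second main result is that the fields with a horseshoe, and hence with positive topological entropy, form an open and dense set. Both results also hold inside each rational flux class, so they apply to generic energy levels of Hamiltonians on $\RR^4$ or on the cotangent bundle of a surface. We make no contact type hypothesis and use no global surface of section. The main tool is a construction of solutions to Taubes's Seiberg--Witten equations whose energy stays bounded on a prescribed region, although the total energy may diverge. We apply it after a surgery that inserts a Klein bottle across the unstable manifold. A parity condition then turns the bounded part of the solutions into a homoclinic orbit.
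\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

In his proof of the three-dimensional Weinstein conjecture~\cite{T07}, Taubes found periodic orbits as the sets where solutions to a perturbed form of the Seiberg--Witten equations concentrate. These equations make sense well beyond the contact setting. Let $M$ be a closed connected 3-manifold with a volume form~$\mu$, and let $X$ be a smooth volume-preserving vector field without zeros. In a metric with volume form $\mu$ for which $X$ has unit length, they read
\begin{equation}\label{SW0}
*F_A=r(X^\flat-\psi^\dagger\si\psi)+\varpi\,,\qquad D_A\psi=0\,,
\end{equation}
where $A$ is a connection, $\psi$ is a spinor, $\varpi$ is a fixed 1-form and $r$ is a large parameter.

The behavior of a sequence of solutions as $r\to\infty$ depends on the \emph{energy} $\int_M X^\flat\wedge F_A$. If it stays bounded, the curvature concentrates on periodic orbits. If it diverges, the normalized energy densities subconverge to an invariant measure~\cite{T09}. The second alternative was investigated by Enciso, Peralta-Salas and Torres de Lizaur~\cite{EPT}. They proved that the nodal sets subconverge to an invariant set when the energy is $o(r^{1/2})$, and that inside a flow box every invariant measure is a limit of solutions. Dynamical information must therefore come from global arguments, and they suggested that the unbounded energy regime could supply new tools for the study of volume-preserving flows.

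In this paper we use that regime to address a question that goes back to Poincar\'e~\cite{Po}: do the hyperbolic periodic orbits of a typical conservative system have homoclinic orbits? A transverse homoclinic orbit produces a horseshoe, so this is closely tied to the question of whether a typical conservative system is chaotic.

Takens~\cite{Tak} gave a positive answer in the $C^1$ topology. In the $C^\infty$ topology, the problem for area-preserving maps was solved on the sphere by Robinson and Pixton~\cite{Ro,Pi}, on the torus by Oliveira~\cite{Ol}, and in higher genus by Le Calvez and Sambarino~\cite{LS}. For three-dimensional Reeb flows, generic positivity of the entropy is due to Colin, Dehornoy, Hryniewicz and Rechtman~\cite{CDHR}. Homoclinic orbits for all the hyperbolic orbits were obtained by Contreras and Oliveira~\cite{CO} for generic geodesic flows of surfaces, and by Colin, Hryniewicz and Rechtman~\cite{CHR} for generic Reeb flows.

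These results on flows rest on surfaces of section, which reduce the problem to the dynamics of an area-preserving map. Such sections exist for generic Reeb flows~\cite{CDHR,CM} and for a dense set of stable Hamiltonian structures~\cite{CR}; see also the recent closing lemma near stable hypersurfaces in~\cite{CEP}. However, neither the contact condition nor stability is generic~\cite{Ca}, and no such reduction is known for general volume-preserving fields. Our objective is to treat the general case.

\subsection{Homoclinic orbits of generic fields}

Let $\fX$ be the space of smooth volume-preserving fields on $(M,\mu)$ without zeros, with the $C^\infty$ topology. The \emph{flux} of $X\in\fX$ is the class $[i_X\mu]\in H^2(M;\RR)$, and $\fX_a\subset\fX$ denotes the set of fields with flux~$a$. All these are Baire spaces. We call a class \emph{rational} if it is a real multiple of an element of $H^2(M;\QQ)$. In particular the zero class, which corresponds to the exact fields considered in~\cite{T09,EPT}, is rational. The \emph{branches} of a hyperbolic periodic orbit~$\ga$ are the components of the immersed surfaces $W^u(\ga)\setminus\ga$ and $W^s(\ga)\setminus\ga$.

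\begin{theorem}\label{T.1}
Let $\fY$ be either $\fX$ or $\fX_a$, with $a$ a rational class. There is a residual subset of $\fY$ whose elements have the following property: for every hyperbolic periodic orbit, each unstable branch meets each stable branch transversally along some orbit.
\end{theorem}

The theorem follows from a $C^\infty$ connecting lemma (Proposition~\ref{P.connect}), which creates a homoclinic orbit in any given branch by a perturbation that vanishes near the periodic orbit.

\subsection{Horseshoes and Hamiltonian systems with two degrees of freedom}

Our second main result does not presuppose any periodic orbit. We say that a flow \emph{has a horseshoe} if it has a hyperbolic periodic orbit with a transverse homoclinic orbit. Its topological entropy is then positive, and its number of periodic orbits grows at least exponentially with the period~\cite{KH}.

\begin{theorem}\label{T.2}
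Let $\fY$ be as in Theorem~\ref{T.1}. The fields that have a horseshoe form an open and dense subset of~$\fY$.
\end{theorem}

Perturbations that fix the flux can be realized by moving a hypersurface in a symplectic manifold, so both theorems have Hamiltonian counterparts.

\begin{corollary}\label{C.ham}
Let $(Z,\Om)$ be a symplectic 4-manifold such that $[\Om]$ is rational (for instance, $\Om$ is exact). Endow the space of smooth proper functions $H:Z\to\RR$ with the Whitney $C^\infty$ topology.
\begin{enumerate}
\item Given $e\in\RR$, for a residual set of functions $H$ the level $H^{-1}(e)$ is regular, each of its components has a horseshoe, and each hyperbolic periodic orbit on it has a homoclinic orbit that is transverse inside the level.
\item For a residual set of functions $H$, there is an open dense set of values $e\in\RR$ such that each component of $H^{-1}(e)$ has a horseshoe.
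\end{enumerate}
\end{corollary}

\begin{remark}
Some hypothesis on the cohomology class is necessary. Herman~\cite{He} showed that a Diophantine linear flow on $\mathbb T^3$ remains orbit equivalent to a linear flow under all small perturbations with the same flux. Hence Theorem~\ref{T.2} fails in that class, and Corollary~\ref{C.ham} fails for some symplectic forms on~$\mathbb T^4$. We do not treat fields with zeros, and we do not prove that homoclinic orbits are dense in the invariant manifolds.
\end{remark}

\subsection{Solutions whose energy is bounded on a prescribed region}

The proofs combine an analytic ingredient and a topological one. The first is Theorem~\ref{T.energy}. Given a function $\chi\geq0$, it provides solutions for fields close to~$X$ whose energy, weighted by~$\chi$, is uniformly bounded. The total energy may diverge, and the limiting measure is then supported in $\{\chi=0\}$. We use the bounded remainder, which disappears when one normalizes the measures.

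To prove this bound we let Taubes's min-max action depend on the field as well as on~$r$, so that the energy becomes a partial derivative of the action. His estimate of the Chern--Simons functional by the energy~\cite[Section~4]{T09} turns into a first order differential inequality, and this keeps the action bounded. We conclude with the monotonicity trick of Struwe~\cite{St}. For nonexact fields we need a nonvanishing theorem of Cristofaro-Gardiner, Prasad and Zhang~\cite{CPZ}.

The second ingredient is a surgery along a circle $\Ga\subset W^u(\ga)$. It does not affect the orbits that miss~$\Ga$, and it creates a one-sided Klein bottle. On the new manifold we choose a spin-c structure that forces the nodal set to cross this surface an odd number of times. The nodal set must then pass near~$\Ga$ and follow $W^u(\ga)$. If $\chi$ vanishes only near~$\ga$, it has bounded length away from~$\ga$, so it must come back to~$\ga$. The surgery borrows the mirror symmetry of Wilson's plugs~\cite{Wi} and, like the twisted plugs of G.~Kuperberg~\cite{Ku}, it changes the manifold. Surgery and Seiberg--Witten theory were combined by Hutchings and Taubes~\cite{HT} to find Reeb chords, through a different mechanism.

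\subsection{Structure of the paper}

Section~\ref{S.setting} sets up the equations for a two-parameter family of fields and collects the estimates we need. The energy bound is proved in Section~\ref{S.energy}. Section~\ref{S.T1} contains the surgery and the proof of Theorem~\ref{T.1}, while Theorem~\ref{T.2} and Corollary~\ref{C.ham} are proved in Section~\ref{S.T2}. In Appendix~\ref{S.minmax} we derive the properties of the min-max action from monopole Floer theory.

\section{Setting and preliminary results}\label{S.setting}

In this section and the next, $N$ is any closed connected oriented 3-manifold and $\om$ is a closed 2-form on $N$ without zeros. We fix a 1-form $\la$ with $\la\wedge\om>0$ and a smooth function $\chi:N\to[0,1]$ that is not identically zero, and we set
\begin{equation}\label{family}
\om_{s,\tau}:=\om+d\big((s\chi+\tau)\la\big)\,,\qquad |s|,|\tau|\leq\de\,.
\end{equation}
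Here $\de>0$ is so small that $\la\wedge\om_{s,\tau}>0$. The \emph{orbits} of $\om_{s,\tau}$ are the integral curves of its kernel, oriented by~$\la$. When $\om$ is exact, we denote the helicity by
\[
\cH(s,\tau):=\int_N\nu_{s,\tau}\wedge\om_{s,\tau}\,,\qquad d\nu_{s,\tau}=\om_{s,\tau}\,.
\]
It is strictly increasing in~$s$, because $\pd_s\cH=2\int_N\chi\la\wedge\om_{s,\tau}$. Unless otherwise stated, constants do not depend on $r$, $s$, $\tau$ or the solution under consideration.

\subsection{Definitions and existence of solutions}

Fix a metric $g$ and a spin-c structure $\fs=(\bS,\si)$, with the conventions of~\cite{KM}. Clifford multiplication by the positive unit vector in $\ker\om_{s,\tau}$ splits the spinor bundle as $\bS=E\oplus K^{-1}E$, where $E$ is the $+i$ eigenbundle. The isomorphism class of $E$ does not depend on $(s,\tau)$. Twisting $\fs$ by a line bundle $L$ replaces $E$ by $E\otimes L$ and adds $2c_1(L)$ to~$c_1(\fs)$.

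\begin{definition*}
The spin-c structure $\fs$ is \emph{admissible} for $\om$ in either of these cases:
\begin{enumerate}
\item $\om$ is exact and $c_1(\fs)$ is torsion.
\item $\om$ is not exact, $c_1(\fs)$ is a positive multiple of $[\om]$ in $H^2(N;\RR)$, and the monopole Floer homology $HM_*(N,\fs)$, defined with exact perturbations, is zero.
\end{enumerate}
\end{definition*}

The last condition excludes only finitely many spin-c structures~\cite[Proposition~3.1.1]{KM}. From now on $\fs$ is admissible.

For a spin-c connection $B$, let $F_B$ be one half of the real-valued curvature of the induced connection on $\det\bS$, so that $[F_B]=\pi c_1(\fs)$. We choose $B_0$ with $F_{B_0}=r_0\om$, where $r_0=0$ in the exact case and $r_0>0$ otherwise. Any other spin-c connection is $\nabla_{B_0}-ib$ for a real 1-form~$b$, and we write $D_b$ for its Dirac operator. For $p=(r,s,\tau)$ with $r\geq1$, consider the equations
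\begin{equation}\label{SW}
db=r\,\om_{s,\tau}-*(\Psi^\dagger\si\Psi)\,,\qquad D_b\Psi=0\,,
\end{equation}
where $\Psi^\dagger\si\Psi$ is the real 1-form $V\mapsto-i\Psi^\dagger\si(V)\Psi$. Their solutions are the critical points of
\begin{equation}\label{action}
\fa_p(b,\Psi):=\frac12\,\fcs-r\int_Nb\wedge\om_{s,\tau}+\int_N\Psi^\dagger D_b\Psi\,,\qquad \fcs:=\int_Nb\wedge db\,.
\end{equation}
Note that the metric does not vary with the parameters. The \emph{energy} and the \emph{weighted energy} of a solution are
\[
\cE:=\int_N\la\wedge db\,,\qquad \cE_\chi:=\int_N\chi\la\wedge db\,.
\]

The following is a version with several parameters of Taubes's min-max construction~\cite{T07,T09}; compare~\cite{CPZ} for the nonexact case. It is proved in Appendix~\ref{S.minmax}.

\begin{proposition}\label{P.minmax}
Let $Q=J\times[-\de',\de']$ be a compact rectangle of parameters $(s,\tau)$. If $\om$ is exact, assume that $\cH\neq0$ on~$Q$. There are constants $\kappa\neq0$, $\ep\in(0,\frac18]$ and $C_1>0$, and an infinite set $\cK$ of nonzero integers, which in the exact case have the sign of $\kappa\cH$, with the following property. For each $k\in\cK$ there is a locally Lipschitz function $c_k$ on $[1,\infty)\times Q$ such that, for almost every~$p$, some solution to~\eqref{SW} satisfies
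\begin{equation}\label{derivs}
c_k=\int_Nb\wedge\om_{s,\tau}-\frac{\fcs}{2r}\,,\qquad \pd_rc_k=\frac{\fcs}{2r^2}\,,\qquad \pd_sc_k=\cE_\chi\,,\qquad \pd_\tau c_k=\cE
\end{equation}
at $p$, together with one of the following conditions:
\begin{enumerate}
\item[(a)] $\big|k-\kappa\big(\fcs+2r_0\int_Nb\wedge\om\big)\big|\leq C_1r^{2-4\ep}$.
\item[(b)] $\om$ is exact, $\Psi=0$ and $r^2\leq C_1|k|$.
\end{enumerate}
\end{proposition}

\subsection{A priori estimates and limits of bounded energy}

Equations~\eqref{SW} are conformally invariant. Indeed, if one replaces $g$ by $e^{2\phi}g$ and $\Psi$ by $e^{-\phi}\Psi$, then $D_b\Psi$ is multiplied by $e^{-2\phi}$ and the 2-form $*(\Psi^\dagger\si\Psi)$ does not change. Take $e^{2\phi}:=|\om_{s,\tau}|_g$, so that $\om_{s,\tau}$ has unit length in the new metric, and write
\[
\psi:=r^{-1/2}e^{-\phi}\Psi=(\al,\be)
\]
according to the splitting of~$\bS$. Then~\eqref{SW} takes the form~\eqref{SW0}, with $A$ the induced connection on~$E$ and with a form $\varpi$ that is independent of~$r$ and smooth in $(s,\tau)$. We can therefore use Taubes's estimates. Below, $Y$ is the vector field in $\ker\om_{s,\tau}$ with $\la(Y)=1$.

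\begin{lemma}[Taubes]\label{L.taubes}
Every solution satisfies
\[
|\al|\leq1+\frac Cr\,,\qquad |\be|^2\leq\frac Cr\big|1-|\al|^2\big|+\frac C{r^2}\,,
\]
\[
|\nabla_A\al|\leq Cr^{1/2}\,,\qquad |\nabla_A\be|+|Y\cdot\nabla_A\al|\leq C\,.
\]
\end{lemma}

This is~\cite[Lemma~3.1]{T09}, the bound on $Y\cdot\nabla_A\al$ being a consequence of the others and of the Dirac equation; see also~\cite[Lemmas~2.2 and~2.3]{T07} and~\cite[Section~2.2]{EPT}. The proof uses only the Weitzenb\"ock formula, the maximum principle and rescaled elliptic estimates, so the exactness of $\om$ plays no role in it.

By the first bound, we can fix a constant $C$ such that
\[
w:=r(1-|\al|^2)+C\geq1\,.
\]
Since $*(\psi^\dagger\si\psi)=(|\al|^2-|\be|^2)\,\om_{s,\tau}+O(|\al||\be|)$, the lemma gives
\begin{equation}\label{db}
db=w\,\om_{s,\tau}+\xi\,,\qquad w\leq Cr\,,\qquad |\xi|\leq Cw^{1/2}\,.
\end{equation}
We associate with the solution the positive measure $m:=w\,\la\wedge\om_{s,\tau}$.

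\begin{lemma}\label{L.bounds}
There are constants $C_0$ and $C$ such that every solution satisfies
\[
m(N)\leq2(\cE+C_0)\,,\qquad \int_N\chi\,dm\leq2(\cE_\chi+C_0)\,,
\]
\[
|\fcs|\leq Cr^{2/3}(\cE+C_0)^{4/3}\,,\qquad |\fcs|\leq Cr^2\,.
\]
\end{lemma}

\begin{proof}
By~\eqref{db} we have $\la\wedge db\geq(\frac12w-C)\,\la\wedge\om_{s,\tau}$ pointwise, which yields the first two bounds. In the integral $\fcs$ we may replace $b$ by its coexact part, whose $L^3$ norm is at most $C\|db\|_{L^{3/2}}$ by elliptic regularity and the Sobolev inequality. Hence
\[
|\fcs|\leq C\|db\|_{L^{3/2}}^2\leq C\|db\|_{L^\infty}^{2/3}\|db\|_{L^1}^{4/3}\,,
\]
and it remains to use that $|db|\leq Cw\leq Cr$.
\end{proof}

The next lemma is a form of Taubes's theorem on sequences of bounded energy. We include a proof because we need to keep track of the weighted energy. As in~\cite{EPT}, it avoids the vortex equations.

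\begin{lemma}\label{L.limit}
Fix $(s,\tau)$, and let $(b_n,\Psi_n)$ be solutions with $r_n\to\infty$, bounded energy and $\cE_\chi+C_0\leq L$. Then there is a finite, possibly empty, union $\La$ of periodic orbits of $\om_{s,\tau}$ such that:
\begin{enumerate}
\item $\PD(c_1(E))\in H_1(N;\ZZ)$ is an integer combination of the orbits in~$\La$.
\item $\int_\La\chi\la\leq CL$.
\item If $\La$ is empty and $\om$ is exact, then $\big|\int_Nb_n\wedge\om_{s,\tau}\big|\leq C$ along a subsequence.
\end{enumerate}
The constant $C$ does not depend on the sequence or on the bound for its energy.
\end{lemma}

\begin{proof}
By Lemma~\ref{L.bounds} we can assume that the measures $m_n$ converge weakly to a finite measure~$m_\infty$ with $\int\chi\,dm_\infty\leq2L$. The forms $\xi_n$ in~\eqref{db} are bounded in~$L^2$. Since $\int_Ndf\wedge db_n=0$, every smooth function $f$ satisfies
\begin{equation}\label{almostinv}
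\Big|\int_NY(f)\,dm_\infty\Big|\leq C'\|df\|_{L^2}\,,
\end{equation}
with $C'$ depending on the sequence. In a flow box with coordinates $(y,t)\in\RR^2\times\RR$ and $Y=\pd_t$, take $f=\zeta_j(y)\phi(t)$. Here $\phi$ has compact support, and the functions $0\leq\zeta_j\leq1$ equal~1 at the origin, have supports shrinking to it, and satisfy $\|\nabla\zeta_j\|_{L^2(\RR^2)}\to0$. In the limit, \eqref{almostinv} gives $\int_{\{y=0\}}\phi'\,dm_\infty=0$. Thus the restriction of $m_\infty$ to any orbit is a constant multiple of~$dt$, which we call the weight of the orbit.

Let $Z_n:=\{|\al_n|^2\leq\frac12\}$. After passing to a subsequence, either all these sets are empty or they converge in the Hausdorff metric. Let $\La$ be empty in the first case, and the union of the orbits that meet the limit in the second. Take $x_n\in Z_n$ converging to a point~$x$. By Lemma~\ref{L.taubes}, there is a uniform $\ell>0$ such that $|\al_n|^2\leq\frac34$ on the tube obtained by flowing, for times $|t|\leq\ell$, a disk of radius $\ell r_n^{-1/2}$ orthogonal to $Y$ at~$x_n$. On this tube $w_n\geq r_n/4$, so its $m_n$-measure has a uniform positive lower bound. The tubes converge to an orbit segment through~$x$. Hence every orbit in $\La$ has weight at least some uniform $c>0$. As $m_\infty$ is finite, $\La$ consists of finitely many periodic orbits, and $c\int_\La\chi\la\leq2L$. This proves~(2).

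For large $n$, the section $\al_n$ of $E$ does not vanish outside a tubular neighborhood of~$\La$, which proves~(1).

If $\La$ is empty, $E$ is trivial. Choose a unit section of $E$ that depends smoothly on $(s,\tau)$, and a gauge in which $\al_n$ is a positive multiple of it. Since $|\al_n|^2>\frac12$, the bound on $Y\cdot\nabla_A\al_n$ shows that $|b_n(Y)|\leq C$. Now $b_n\wedge\om_{s,\tau}=b_n(Y)\,\la\wedge\om_{s,\tau}$, and the integral of this form is gauge invariant when $\om$ is exact. This proves~(3).
\end{proof}

\section{An energy bound on a prescribed region}\label{S.energy}

In this section we prove our main analytic result. Its essential feature is that the constant $C_s$ does not depend on~$j$, whereas the bound for the total energy does.

\begin{theorem}\label{T.energy}
Let $\fs$ be admissible and fix a sign. For almost every $s\in(-\de,\de)$ there are a constant $C_s$ and a sequence of nonzero numbers $\tau_j\to0$ of the given sign such that the following holds for each~$j$:
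\begin{enumerate}
\item There are solutions to~\eqref{SW} with parameters $(r_n,s,\tau_j)$ and $r_n\to\infty$ whose energy is bounded and which satisfy $\cE_\chi\leq C_s$.
\item There is a finite union $\La_j$ of periodic orbits of $\om_{s,\tau_j}$ such that $\PD(c_1(E))$ is an integer combination of them and $\int_{\La_j}\chi\la\leq C_s$.
\end{enumerate}
\end{theorem}

We take $Q$ and $k$ as in Proposition~\ref{P.minmax} and work with the function
\[
u_k:=c_k+C_0(s+\tau)\,.
\]
By~\eqref{derivs} and Lemma~\ref{L.bounds}, almost everywhere
\begin{equation}\label{monotone}
\pd_\tau u_k=\cE+C_0\geq0\,,\qquad \pd_su_k=\cE_\chi+C_0\geq0\,.
\end{equation}
The following lemma says that increasing $r$ changes $u_k$ less than a small shift in~$\tau$ does.

\begin{lemma}\label{L.propagation}
Define $R_k$ by $C_1R_k^{2-4\ep}=|k|$. There is a constant $C_2$ such that
\[
u_k(R,s,\tau-C_2R^{-\ep})\leq u_k(r,s,\tau)\leq u_k(R,s,\tau+C_2R^{-\ep})
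\]
whenever $r\geq R\geq\max(R_k,1)$, $s\in J$ and $|\tau|+C_2R^{-\ep}\leq\de'$. If $\om$ is exact, $C_2$ does not depend on~$k$.
\end{lemma}

\begin{proof}
We first claim that, for $r\geq R_k$, the solutions of Proposition~\ref{P.minmax} satisfy
\begin{equation}\label{cs2}
|\fcs|\leq Cr^{2-4\ep}\,.
\end{equation}
Note that $|k|\leq C_1r^{2-4\ep}$ in this range. If $\om$ is exact, then $r_0=0$ and the claim is immediate in case~(a), while in case~(b) we have $|\fcs|=r^2|\cH|\leq C|k|$. The constant is independent of~$k$.

If $\om$ is not exact, the bound $|\fcs|\leq Cr^2$ gives $|\pd_rc_k|\leq C$, so $|c_k|\leq Cr$ with a constant that depends on~$k$. The first identity in~\eqref{derivs} and the bound $|db|\leq Cr$ then show that $|\int_Nb\wedge\om|\leq Cr$, and~\eqref{cs2} follows from~(a).

Interpolating between Lemma~\ref{L.bounds} and~\eqref{cs2}, we get
\[
|\fcs|\leq C\big(r^{2/3}(\cE+C_0)^{4/3}\big)^{3/4}\big(r^{2-4\ep}\big)^{1/4}=Cr^{1-\ep}(\cE+C_0)\,.
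\]
By~\eqref{derivs} and~\eqref{monotone}, this means that for a suitable $C_2$
\[
|\pd_ru_k|\leq\ep C_2\,r^{-1-\ep}\,\pd_\tau u_k
\]
almost everywhere in $\{r\geq R_k\}$. Hence $u_k(r,s,\tau_0+C_2r^{-\ep})$ is nonincreasing in~$r$ and $u_k(r,s,\tau_0-C_2r^{-\ep})$ is nondecreasing in~$r$. This holds for almost all $(s,\tau_0)$ by Fubini's theorem, and then for all of them by continuity. The lemma follows because $u_k$ is nondecreasing in~$\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.energy}]
In the exact case $\cH(s,0)$ vanishes for at most one value of~$s$. It therefore suffices to prove the theorem for almost every $s\in J$, where $Q=J\times[-\de',\de']$ is as in Proposition~\ref{P.minmax}. Fix any $k\in\cK$, and take $R\geq\max(R_k,1)$ with $C_2R^{-\ep}\leq\de'/2$. By Lemma~\ref{L.propagation}, there is a constant $C_3$ such that
\[
|u_k|\leq C_3\quad\text{on }[R,\infty)\times J\times[-\de'/2,\de'/2]\,.
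\]
By Fubini's theorem we can choose $R\leq r_n\to\infty$ so that, for almost every $(s,\tau)$, the conclusion of Proposition~\ref{P.minmax} holds at all the points $(r_n,s,\tau)$.

Let $I_j$ be the interval $(0,1/j)$ or $(-1/j,0)$, according to the given sign, with $j\geq2/\de'$. Define
\[
\Phi_j(s,\tau):=\liminf_{n\to\infty}\Big(\pd_su_k+\frac1j\,\pd_\tau u_k\Big)(r_n,s,\tau)\,,\qquad \overline\Phi_j(s):=j\int_{I_j}\Phi_j(s,\tau)\,d\tau\,.
\]
Both derivatives are nonnegative. Integrating the first one in $s$ and the second one in~$\tau$, Fatou's lemma gives
\[
\int_J\overline\Phi_j\,ds\leq2C_3(1+|J|)\,.
\]
A second application of Fatou's lemma shows that $\liminf_j\overline\Phi_j(s)<\infty$ for almost every $s\in J$.

For almost every such $s$ we can thus find a constant $L$ and, for infinitely many~$j$, a value $\tau_j\in I_j$ with $\Phi_j(s,\tau_j)<L$ at which Proposition~\ref{P.minmax} applies for all~$n$. By~\eqref{monotone}, a subsequence of the corresponding solutions satisfies
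\[
\cE_\chi+C_0\leq L\,,\qquad \cE+C_0\leq jL\,.
\]
This proves~(1), and (2) follows from Lemma~\ref{L.limit}.
\end{proof}

The set $\La_j$ could be empty when $E$ is trivial. For the proof of Theorem~\ref{T.2} we need to know that this can be avoided.

\begin{proposition}\label{P.orbit}
If $[\om]$ is rational, there are arbitrarily small parameters $(s,\tau)$ for which $\om_{s,\tau}$ has a periodic orbit.
\end{proposition}

\begin{proof}
Let $\fs_0$ be the spin-c structure induced by a spin structure. If $\om$ is not exact, choose a line bundle $L$ such that $c_1(L)$ is a positive multiple of~$[\om]$. For large~$n$ the structure $\fs_0\otimes L^n$ is admissible and has $c_1(E)\neq0$, so Theorem~\ref{T.energy} gives the result.

Suppose now that $\om$ is exact, and take $\fs=\fs_0$. Choose a rectangle $Q$ as close to the origin as we wish on which $\cH\neq0$. We assume that $\cH>0$ on~$Q$; in the other case the inequalities for $\fcs$ and $c_k$ below are reversed.

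Fix $\rho>1$. If $|k|$ is large, condition~(a) cannot hold for $r\leq\rho$, because $|\fcs|\leq Cr^2$. So $\Psi=0$ and $db=r\om_{s,\tau}$ in this range, and $c_k(\rho,s,\tau)=\frac12\rho\,\cH(s,\tau)$. For $r\leq R_k$ we have $\fcs\geq0$. Indeed, this is clear in case~(b), and in case~(a) it follows from $|k-\kappa\,\fcs|\leq|k|$ because $k$ has the sign of~$\kappa$. Hence $c_k$ is nondecreasing in $r$ on $[\rho,R_k]$. Since $R_k\to\infty$ as $|k|\to\infty$, Lemma~\ref{L.propagation} shows that for large $|k|$
\begin{equation}\label{lower}
c_k(r,s,\tau)\geq\frac\rho2\min_Q\cH-C\qquad\text{if }r\geq R_k,\ s\in J,\ |\tau|\leq\de'/2\,,
\end{equation}
with $C$ independent of $\rho$ and~$k$.

The proof of Theorem~\ref{T.energy}, carried out with this~$k$, yields such a pair $(s,\tau)$ and a sequence of solutions with bounded energy that satisfy~\eqref{derivs}. By Lemma~\ref{L.bounds}, $\fcs/r_n\to0$ along this sequence. If $\om_{s,\tau}$ had no periodic orbits, item~(3) of Lemma~\ref{L.limit} would give $\liminf_n|c_k(r_n,s,\tau)|\leq C$, with $C$ independent of $\rho$ and~$k$. This contradicts~\eqref{lower} when $\rho$ is large.
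\end{proof}

\section{Klein bottles and homoclinic orbits: proof of Theorem~\ref{T.1}}\label{S.T1}

Theorem~\ref{T.1} is a consequence of the following connecting lemma. We prove it in Steps~1 to~5, and deduce the theorem in Step~6.

\begin{proposition}\label{P.connect}
Let $X\in\fX$ have rational flux, let $\ga$ be a hyperbolic periodic orbit, and let $W$ be an unstable branch of~$\ga$. There are fields $X'\in\fX$, arbitrarily $C^\infty$-close to $X$ and with the same flux, that coincide with $X$ near $\ga$ and for which the branch corresponding to $W$ contains a transverse homoclinic orbit.
\end{proposition}

\subsection{Step 1: a flow box across the unstable manifold}

Write $\om:=i_X\mu$. Let $\cT$ be a compact tubular neighborhood of $\ga$ that contains no other complete orbit. The branch $W$ is a cylinder, and $\ga$ is repelling inside $W^u(\ga)$. We can therefore choose an embedded circle $\Ga\subset W$, nowhere tangent to~$X$, that meets each orbit in $W$ exactly once. We take it so close to $\ga$ that $\Ga$ and its backward orbit lie in the interior of~$\cT$. In $\cT$ it is homotopic to $\ga$ or to its double cover.

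Extend $\Ga$ to a thin annulus transverse to~$X$. As $\om$ is an area form on this annulus, there are coordinates near $\Ga$ in which $\om=dx\wedge d\te$ and $\Ga=\{x=0\}$. Adding a multiple $z$ of the flow time and rescaling $x$ and~$\te$, we obtain a flow box
\[
\cB=\big\{(x,z,\te):\ |x|\leq4,\ |z|\leq8,\ \te\in S^1\big\}\,,\qquad S^1:=\RR/\ell_0\ZZ\,,
\]
for some small $\ell_0>0$, contained in the interior of $\cT\setminus\ga$. Near $\cB$ we have $\om=dx\wedge d\te$, the field $X$ is a positive multiple of~$\pd_z$, and $\Ga=\{x=z=0\}$. We set $\Ga^\pm:=\{x=0,\ z=\pm8\}$.

\begin{lemma}\label{L.noreturn}
If a field agrees with $X$ on $\cT$, no forward orbit starting on $\Ga^+$ meets~$\Ga^-$.
\end{lemma}

\begin{proof}
The backward orbit of a point of $\Ga^-$ lies in~$\cT$, so it is part of an orbit of $X$ in~$W$. If it contained a point of~$\Ga^+$, this orbit of $X$ would meet $\Ga$ twice.
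\end{proof}

\subsection{Step 2: the surgery}

Consider the annulus $\cA:=[-3,3]\times(\RR/2\pi\ZZ)$, with coordinates $(\rho,\vp)$ and the free involution
\[
\iota(\rho,\vp):=(-\rho,\vp+\pi)\,.
\]
Let $f$ be a smooth function on $[-3,3]$ such that $f(\rho)=|\rho|$ for $|\rho|\geq2$, whose only critical point is a minimum at $\rho=-1$ with $f(-1)=0$. Define
\[
h(\rho,\vp):=f(\rho)\cos^2\frac\vp2-f(-\rho)\sin^2\frac\vp2\,.
\]
Using that $\pd_\vp h=-\frac12\big(f(\rho)+f(-\rho)\big)\sin\vp$, one checks the following properties:
\begin{enumerate}
\item[(H1)] $h\circ\iota=-h$, and $h=\rho\cos\vp$ for $\rho\geq2$.
\item[(H2)] The only critical points of $h$ are $v:=(-1,0)$ and $\iota(v)$, and $h$ vanishes there.
\item[(H3)] $h\geq0$ on the circle $\{\rho=1\}$, and $h\leq0$ on the circle $\{\rho=-1\}$.
\item[(H4)] $h>0$ on the segment $\{\vp=0\}$, except at~$v$.
\end{enumerate}

Extend $\iota$ to $\cA\times S^1$ by $\te\mapsto-\te$. This involution is free and preserves the orientation. The quotient $G$ is a twisted interval bundle over the image of $\{\rho=0\}$, which is a one-sided Klein bottle. Choose a $\iota$-invariant 1-form $\eta$ on~$\cA$, supported near $v$ and~$\iota(v)$, with $d\eta\neq0$ at these points. By (H1) and~(H2), the forms
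\[
\om_\pm:=d(h\,d\te\pm\eta)
\]
descend to $G$ and have no zeros.

We now replace the two solid tori in $\cB$ that lie over the disks of radius~3 centered at $(x,z)=(0,-4)$ and $(0,4)$ by two copies $G_1$ and $G_2$ of~$G$. The collar $\{2\leq\rho\leq3\}$ of each copy is identified with the collar of the corresponding solid torus by using $(\rho,\vp)$ as polar coordinates:
\[
x=\rho\cos\vp\,,\qquad z=\mp4+\rho\sin\vp\,.
\]
This turns $\cB$ into a manifold~$\Pi$, and $M$ into a closed connected oriented manifold~$N$. By~(H1), the forms $\om_+$ on~$G_1$, $\om_-$ on~$G_2$ and $\om$ elsewhere define a closed 2-form $\wom$ on $N$ without zeros. On $\Pi$ it has a primitive that equals $x\,d\te$ near~$\pd\Pi$. We denote by $\Si$ the Klein bottle in~$G_1$.

The purpose of the second copy is to undo the effect of the first one on the orbits:

\begin{lemma}\label{L.transit}
The orbit of $\wom$ that enters $\Pi$ at a point $(x,-8,\te)$ with $x\neq0$ leaves it at $(x,8,\te)$.
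\end{lemma}

\begin{proof}
We can assume that $|x|<3$. Let $\varsigma$ be an area form on $\cA$ equal to $dz\wedge dx$ for $\rho\geq2$, and define $V$ by $i_V\varsigma=dh$. The orbits of $\om_\pm$ lift to the integral curves of
\[
V\pm\frac{d\eta}{\varsigma}\,\pd_\te
\]
on $\cA\times S^1$. Lift the orbit so that it enters $G_1$ through $\{\rho=3\}$. Its projection to $\cA$ follows the level set $\{h=x\}$, which is compact and regular by~(H2), so it reaches $\pd\cA$ again. By~(H3) it cannot cross both circles $\{\rho=\pm1\}$. Hence it leaves through the other point of $\{\rho=3\}$ where $h=x$. Meanwhile $\te$ changes by an amount that depends only on~$x$. In $G_2$ the projection is the same and the change in $\te$ is the opposite one.
\end{proof}

\subsection{Step 3: choice of the spin-c structure}

Since $\Ga$ is homologically nontrivial in the solid torus~$\cT$, there is a 1-form $\vartheta$ on $M$ that is closed on $\cT$ and satisfies $\int_\Ga\vartheta=1$. The form $d\vartheta$ vanishes on~$\cT$, so we can also regard it as a closed form on~$N$, where it need not be exact. For small $t$ we set
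\[
\om^t:=\om+t\,d\vartheta\quad\text{on }M\,,\qquad \wom^t:=\wom+t\,d\vartheta\quad\text{on }N\,.
\]
We call a closed curve or a class in $H_1(N;\ZZ)$ \emph{odd} if its intersection number with $\Si$ is~1 modulo~2.

\begin{lemma}\label{L.spinc}
There are arbitrarily small values of $t$ for which $N$ has a spin-c structure that is admissible for $\wom^t$ and such that $\PD(c_1(E))$ is odd.
\end{lemma}

\begin{proof}
Let $\zeta$ be a cutoff function on $M$ that equals~1 near $\cB$ and is supported in a slightly larger flow box. The closed forms $\om-d(\zeta x\,d\te)$ and $d\vartheta$ vanish near~$\cB$, so they define classes $a$ and $a'$ in
\[
H^2(M,\cB;\RR)\cong H^2(N,\Pi;\RR)\,.
\]
The image of $a+ta'$ in $H^2(N;\RR)$ is $[\wom^t]$, because $x\,d\te$ extends to a primitive of $\wom$ on~$\Pi$.

The class $a'$ is the image of a generator of $H^1(\cB;\ZZ)$ under the connecting homomorphism. It is therefore rational, and it spans the kernel of the surjection $H^2(M,\cB;\RR)\to H^2(M;\RR)$, which sends $a$ to~$[\om]$. By hypothesis $[\om]\in\varrho H^2(M;\QQ)$ for some $\varrho>0$. It follows that $[\wom^{t}]\in\varrho H^2(N;\QQ)$ for a dense set of values of~$t$. Fix a small such value~$t_1$.

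The class $a'$ is also represented by $\pm\ell_0^{-1}d\zeta\wedge d\te$. So, up to sign, its image in $H^2(N;\RR)$ is Poincar\'e dual to the meridian $\pd\Pi\cap\{\te=0\}$. Let $l_i\subset G_i$ be the loop $\{\rho=0,\ 0\leq\vp\leq\pi,\ \te=0\}$. Twice this loop is homotopic to $\{\rho=3,\ \te=0\}$, so the meridian is homologous to $2(l_1+l_2)$. Moreover $l_1$ is odd, since the normal bundle of $\Si$ is nontrivial along it, while $l_2$ misses~$\Si$. Let $L_1$ be the line bundle with $c_1(L_1)=\PD(l_1+l_2)$.

Let $\fs_0$ be the spin-c structure induced by a spin structure on~$N$, and let $E_0$ be the associated bundle~$E$, which is the same for all small~$t$. For arbitrarily large integers $q$ there is a line bundle $L_0$ whose real Chern class is $(q/\varrho)[\wom^{t_1}]$. Choose $j\in\{0,1\}$ so that, with $L:=L_0\otimes L_1^j$, the class $\PD(c_1(E_0\otimes L))$ is odd. In real cohomology,
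\[
c_1(L)=\frac q\varrho\,[\wom^t]\,,\qquad t:=t_1\pm\frac{j\varrho}{2q}\,.
\]
For any large odd integer $n$, the structure $\fs_0\otimes L^n$ has the required properties. This includes the case $[\wom^t]=0$, in which its Chern class is torsion.
\end{proof}

\subsection{Step 4: the odd periodic orbits}

Near $\Pi$ the translations in $\te$ are defined up to sign and preserve~$\wom$. By averaging and using a partition of unity, we find a 1-form $\la$ on $N$ with $\la\wedge\wom>0$ that is invariant under these translations on~$\Pi$. Let $\chi:N\to[0,1]$ be a smooth function whose zero set is exactly $(\cT\setminus\cB)\cup\Pi$.

Fix a small $t$ and a spin-c structure as in Lemma~\ref{L.spinc}, and consider the family~\eqref{family} based at~$\wom^t$:
\[
\om_{s,\tau}:=\wom^t+d\big((s\chi+\tau)\la\big)\,.
\]
On $\Pi$ it reduces to $\wom+\tau\,d\la$. Define
\[
h_\tau:=h+\tau\la(\pd_\te)
\]
on the double covers of $G_1$ and $G_2$, and by the same formula with $h=x$ on the rest of~$\Pi$. The invariance of $\la$ gives $i_{\pd_\te}\om_{s,\tau}=-dh_\tau$, so $h_\tau$ is constant along orbits. Since $h_\tau\circ\iota=-h_\tau$, the function $|h_\tau|$ is a well defined first integral on~$\Pi$.

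Over the point $v$ the kernel of $\om_+$ is spanned by~$\pd_\te$, so $\la(\pd_\te)(v)\neq0$ on the cover of~$G_1$. From now on we only consider small values of $\tau$ with the sign for which
\begin{equation}\label{sign}
\tau\,\la(\pd_\te)(v)>0\,.
\end{equation}
Then (H4) implies that $h_\tau>0$ on the whole subset $\{\vp=0\}$ of the cover of~$G_1$.

\begin{lemma}\label{L.odd}
Every odd periodic orbit of $\om_{s,\tau}$ contains a point of $\Pi$ with $z=8$ and $|x|\leq C|\tau|$.
\end{lemma}

\begin{proof}
Let $O$ be such an orbit, and suppose first that $O\subset G_1$. Being odd, it lifts to a path that joins a point to its image under~$\iota$. The function $h_\tau$ is constant on this path and changes sign under~$\iota$, so it vanishes on the preimage of~$O$. This preimage is a closed curve along which $\vp$ changes by an odd multiple of~$2\pi$. It therefore meets $\{\vp=0\}$, where $h_\tau>0$, which is a contradiction.

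Hence $O$ is not contained in~$G_1$. Only finitely many of its arcs in the interior of $G_1$ meet~$\Si$, and one of them has odd intersection number with it. A lift of this arc joins $\{\rho=3\}$ to $\{\rho=-3\}$, so (H3) shows that $|h_\tau|\leq C|\tau|$ on it.

Follow the orbit forward from this arc. While it remains in~$\Pi$, its points outside the interiors of $G_1$ and $G_2$ satisfy $|x|\leq C|\tau|$, and there its direction is close to~$\pd_z$. So it leaves $G_1$ through the top, crosses $\{z=0\}$ and enters~$G_2$. As it is periodic it must leave~$G_2$, again through the top, and then it reaches $\{z=8\}$.
\end{proof}

\subsection{Step 5: the homoclinic orbit}

We apply Theorem~\ref{T.energy} with the sign fixed in~\eqref{sign}. It gives an arbitrarily small~$s$, a constant~$C_s$, a sequence $\tau_j\to0$ and sets~$\La_j$. Since $\PD(c_1(E))$ is odd, each $\La_j$ contains an odd periodic orbit $O_j$ of~$\om_{s,\tau_j}$, and
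\begin{equation}\label{length}
\int_{O_j}\chi\la\leq C_s\,.
\end{equation}
By Lemma~\ref{L.odd}, after passing to a subsequence there are points $y_j\in O_j$ that converge to a point $y\in\Ga^+$.

The form $\chi\la$ vanishes near~$\Pi$, so we can regard it as a form on $M$ that vanishes on~$\cT$. Define $X_s$ by
\[
i_{X_s}\mu=\om+d(t\vartheta+s\chi\la)\,.
\]
This field is as close to $X$ as we wish, has the same flux, and agrees with $X$ on~$\cT$. The point $y$ lies on its branch corresponding to~$W$. We claim that the forward $X_s$-orbit of $y$ converges to~$\ga$.

By Lemma~\ref{L.noreturn}, whenever this orbit enters $\cB$ it does so with $x\neq0$. By Lemma~\ref{L.transit}, its part outside $\cB$ coincides with the part outside $\Pi$ of the forward orbit of $y$ for~$\om_{s,0}$. In particular, the latter never returns to~$y$.

Suppose that the claim is false. Then the limit set of the forward $X_s$-orbit of $y$ is not contained in~$\cT$, so it contains a point where $\chi>0$. The integral of $\chi\la$ along the forward orbit is therefore infinite. Parametrize the orbits of $\om_{s,\tau}$ by~$\la$, and choose $T$ so that the integral of $\chi\la$ over the segment $[0,T]$ of the $\om_{s,0}$-orbit of $y$ exceeds~$C_s$. For large~$j$ the same is true for the $\om_{s,\tau_j}$-orbit of~$y_j$. Moreover, the period of $O_j$ exceeds~$T$ for large~$j$, since otherwise $y$ would be periodic. This contradicts~\eqref{length}, and so the orbit of $y$ is homoclinic to~$\ga$.

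It remains to make it transverse. We use the following standard device. In a flow box $D\times[0,1]$, where $D$ is a disk, the 2-form of the field is the area form of~$D$. Adding $d(P\,dz)$, with $z$ the last coordinate and $P$ a function supported in the interior, does not change the flux. It replaces the transition map of the box by the time-one map of the Hamiltonian~$P(\cdot,z)$.

Take such a box, disjoint from~$\ga$, that the homoclinic orbit crosses only along $\{0\}\times[0,1]$. Let $P$ generate a small rotation near the center of~$D$. The homoclinic orbit persists, and the tangent plane to $W^u(\ga)$ along it is rotated with respect to that of~$W^s(\ga)$. This proves Proposition~\ref{P.connect}.\qed

\subsection{Step 6: genericity}

Consider the triples $(X,\ga,W)$, where $X\in\fY$, $\ga$ is a hyperbolic periodic orbit of $X$ and $W$ is one of its branches. They form a separable metrizable space, and its projection to $\fY$ is a local homeomorphism because hyperbolic orbits persist. So countably many continuous sections $(\ga_i,W_i)$, defined on open sets $\cU_i\subset\fY$, cover all the triples.

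The set of fields in $\cU_i$ for which $W_i$ contains a transverse homoclinic orbit is open. It is also dense. Indeed, if $\fY=\fX$ we first add a small closed form to $i_X\mu$ to make the flux rational. We then apply Proposition~\ref{P.connect}, to $X$ if $W_i$ is unstable and to $-X$ if it is stable. Hence, outside a countable union of nowhere dense sets, every branch of every hyperbolic orbit contains a transverse homoclinic orbit.

For such a field, let $W$ be an unstable branch and $W'$ a stable branch of the same orbit~$\ga$. By the inclination lemma~\cite{KH}, $W$ accumulates in the $C^1$ topology on a neighborhood in $W^u(\ga)$ of any given point. As $W^u(\ga)$ crosses $W'$ transversally somewhere, so does~$W$. Theorem~\ref{T.1} follows.\qed

\section{Density of horseshoes}\label{S.T2}

\subsection{Proof of Theorem~\ref{T.2}}

Having a horseshoe is an open condition, so we only need to prove density. As in Step~6, we can assume that the flux is rational; the remaining perturbations do not change it. By Proposition~\ref{P.orbit}, applied with $N=M$, we can assume that $X$ has a periodic orbit. In view of Proposition~\ref{P.connect}, it suffices to produce a hyperbolic one. This is classical (compare~\cite{Ze}), and we recall the argument. All the perturbations are of the kind described at the end of Step~5.

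Let $F$ be the Poincar\'e map of the orbit, an area-preserving germ that fixes $0\in\mathbb C$. If $|\operatorname{tr}DF(0)|\geq2$, then $DF(0)$ is a limit of hyperbolic matrices, and a small perturbation makes the orbit hyperbolic.

Otherwise we compose with a small rotation so that the eigenvalues are not roots of unity. For any~$n$, the Birkhoff normal form gives area-preserving coordinates in which
\[
F(\zeta)=F_0(\zeta)+O(|\zeta|^n)\,,\qquad F_0(\zeta):=e^{i\Theta(|\zeta|^2)}\zeta\,.
\]
Then $F^{-1}\circ F_0$ is the time-one map of a Hamiltonian of order $O(|\zeta|^{n+1})$. Cutting this Hamiltonian off in a small disk, we arrange that $F=F_0$ near the origin by a perturbation of the field that is small in~$C^{n-1}$. Since $n$ is arbitrary, it can be taken in any given $C^\infty$ neighborhood of zero. After another small rotation, $\Theta/2\pi$ is rational on some circle in this region. The points of this circle are periodic and their linearized return maps have trace~2, so we are back in the first case.\qed

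\subsection{Proof of Corollary~\ref{C.ham}}

The proper functions for which $e$ is a regular value form an open dense set. Let $H$ be one of them and let $M$ be one of the finitely many components of $H^{-1}(e)$. For a suitable volume form $\mu$ on~$M$, the Hamiltonian field satisfies $i_X\mu=\Om|_M$, so its flux is rational.

Any small perturbation of $X$ with the same flux has 2-form $\Om|_M+d\nu$, with $\nu$ small. Extend $\nu$ to a small 1-form $\tilde\nu$ supported in a fixed compact neighborhood of~$M$ that misses the other components. Moser's argument gives a diffeomorphism $\Phi$, close to the identity and supported in that neighborhood, with $\Phi^*\Om=\Om+d\tilde\nu$. Then $\Phi$ carries the orbits of the perturbed field to those of the Hamiltonian $H\circ\Phi^{-1}$ on the component $\Phi(M)$ of its level~$e$.

Thus the perturbations in Proposition~\ref{P.connect} and in the proof of Theorem~\ref{T.2} are realized by small perturbations of~$H$. Transverse homoclinic orbits persist when $H$ or $e$ vary slightly, so the argument in Step~6 proves~(1). For~(2), intersect the residual sets given by~(1) over all $e\in\QQ$. For $H$ in this intersection, the regular values for which every component of the level has a horseshoe form an open set that contains~$\QQ$.\qed

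\appendix

\section{The min-max action}\label{S.minmax}

In this appendix we prove Proposition~\ref{P.minmax}. We use monopole Floer homology with integer coefficients, as constructed in~\cite{KM}.

\subsection{Preliminaries}

Up to normalization, $\fa_p$ is the Chern--Simons--Dirac functional perturbed by the closed form $r_0\om+r\om_{s,\tau}$. A gauge transformation in the class $[u]\in H^1(N;\ZZ)$ changes $\fa_p$ by a nonzero multiple of $[u]\smile[\om]$, and the Floer degree by a nonzero multiple of $[u]\smile c_1(\fs)$. Let $\cG_0$ be the group of gauge transformations with $[u]\smile[\om]=0$. Since $\fs$ is admissible, the action and an integer degree are both well defined modulo~$\cG_0$. We normalize the degree using the spectral flow of the extended Hessian from a fixed reference operator.

To achieve transversality one adds to $\fa_p$ a gauge-invariant function $f_\fq$, whose gradient $\fq$ is a generic element of a Banach space of tame perturbations~\cite[Section~11.6]{KM}. We choose the norm so that $|f_\fq|\leq\|\fq\|$ and $\|\fq(b,\Psi)\|_{L^2}\leq\|\fq\|(1+\|\Psi\|_{L^2})$. The critical points in the blown-up configuration space, modulo~$\cG_0$, then generate $\ZZ$-graded complexes that are finitely generated in each degree, and the differentials do not increase $\fa_p+f_\fq$. We select the complex and the set $\cK$ as follows; the constant $\kappa$ is defined in Step~2 below.

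\emph{The exact case.} There are two complexes that contain the irreducible critical points. The ``from'' complex also contains the boundary-unstable reducibles, and its homology is nonzero in infinitely many negative degrees. The ``to'' complex contains instead the boundary-stable reducibles, and its homology is nonzero in infinitely many positive degrees~\cite[Section~35.1]{KM}. We use the first one if $\kappa\cH<0$ and the second one if $\kappa\cH>0$, and let $\cK$ be the corresponding set of degrees.

\emph{The nonexact case.} The periods of $\fa_p$ are $-r/r_0$ times those of the unperturbed functional. So the perturbation is negatively monotone~\cite[Definition~29.1.1]{KM}, and there are no reducibles. By~\cite[Theorems~31.1.1 and~31.5.1]{KM}, the resulting homology fits into an exact triangle with $HM_*(N,\fs)$ and the group $\overline{HM}_*(N,\fs,c_b)$ of a balanced perturbation; compare~\cite[Corollary~1.5]{LT}. The first group vanishes by admissibility. The second is nonzero for every closed oriented 3-manifold and every nontorsion spin-c structure, by a theorem of~\cite{CPZ}; see also~\cite[Section~2.1]{CPPZ}. Our $\ZZ$-graded complex is the periodic extension of the cyclically graded one in~\cite{KM}, so its homology is nonzero for an infinite set $\cK$ of nonzero degrees.

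\subsection{Proof of Proposition~\ref{P.minmax}}

Fix $k\in\cK$. For a small generic~$\fq$, let $a(p,\fq)$ be the least number $a$ such that some nonzero homology class of degree $k$ is represented by generators with $\fa_p+f_\fq\leq a$. It is the action of a generator of degree~$k$.

\subsubsection*{Step 1: Lipschitz continuity}

In this step $p$ ranges over a compact set, on which the constants may depend. The Weitzenb\"ock formula gives, for any configuration $x=(b,\Psi)$ with connection~$B$,
\begin{multline*}
\|F_B+*(\Psi^\dagger\si\Psi)\|_{L^2}^2+2\|D_b\Psi\|_{L^2}^2\\
=\|F_B\|_{L^2}^2+\|\Psi\|_{L^4}^4+2\|\nabla_B\Psi\|_{L^2}^2+\frac12\int_N\operatorname{scal}|\Psi|^2\,.
\end{multline*}
Hence, for $\|\fq\|\leq1$,
\[
\|db\|_{L^2}^2+\|\Psi\|_{L^4}^4+\|\nabla_B\Psi\|_{L^2}^2\leq C\big(1+\|\grad(\fa_p+f_\fq)(x)\|_{L^2}^2\big)\,.
\]
The left hand side controls $\pd_s\fa_p$, $\pd_\tau\fa_p$, and the first and last terms in~\eqref{action}. The remaining term in~\eqref{action} is $r\,\pd_r\fa_p$. Therefore
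\begin{equation}\label{partial}
|\pd_p\fa_p(x)|\leq C\big(1+|\fa_p(x)|+\|\grad(\fa_p+f_\fq)(x)\|_{L^2}^2\big)\,.
\end{equation}

Suppose that $\epsilon:=|p-p'|+\|\fq\|+\|\fq'\|$ is small. Join $(p,\fq)$ to $(p',\fq')$ by a generic path of speed $O(\epsilon)$ that is constant outside $0\leq t\leq1$. Let $x(t)$ be a downward gradient trajectory of the resulting time-dependent functional, and let $\phi(t)$ be the value of this functional at~$x(t)$. Outside $[0,1]$ we have $\phi'=-\|\dot x\|_{L^2}^2$. On $[0,1]$, Equation~\eqref{partial} yields
\[
\phi'\leq-\|\dot x\|_{L^2}^2+C\epsilon\big(1+|\phi|+\|\dot x\|_{L^2}^2\big)\leq-\frac12\|\dot x\|_{L^2}^2+C\epsilon(1+|\phi|)\,.
\]
By Gronwall's inequality,
\begin{equation}\label{shift}
\phi(+\infty)\leq\phi(-\infty)+C\epsilon\big(1+|\phi(-\infty)|\big)\,,
\end{equation}
and $\int\|\dot x\|_{L^2}^2\,dt$ is bounded in terms of $\phi(\pm\infty)$. The latter is the energy bound required by the compactness theorems of~\cite{KM}, and it holds in the same way for homotopies of such paths. So the continuation maps are defined and induce isomorphisms in homology. By~\eqref{shift},
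\[
a(p',\fq')\leq a(p,\fq)+C\epsilon\big(1+|a(p,\fq)|\big)\,,
\]
and the same is true with the two pairs exchanged. Thus $a(p):=\lim_{\fq\to0}a(p,\fq)$ exists and is locally Lipschitz. We define
\[
c_k(p):=-a(p)/r\,.
\]

\subsubsection*{Step 2: the degree}

Fix $p$, let $\fq_n\to0$, and let $x_n$ be generators of degree $k$ with action $a(p,\fq_n)$. By compactness, a subsequence of the underlying configurations converges modulo gauge to a solution $x=(b,\Psi)$ of~\eqref{SW}. As the actions are bounded, we can take the gauge transformations in~$\cG_0$. Then $\fa_p(x)=a(p)$, which is the first identity in~\eqref{derivs}.

By Lemma~\ref{L.taubes} we have $|\Psi|\leq Cr^{1/2}$, $|F_B|\leq Cr$ and $|\nabla F_B|\leq Cr^{3/2}$, where the constants are again uniform. Under these curvature bounds, Taubes~\cite[Proposition~2.2 and Theorem~2]{T07b} proved two facts:
\begin{itemize}
\item $D_b$ has $O(r^{3/2})$ eigenvalues in any interval $[-Cr^{1/2},Cr^{1/2}]$.
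\item The spectral flow from $D_0$ to $D_b$ equals a universal nonzero multiple of
\[
S:=\int_Nb\wedge(db+2F_{B_0})=\fcs+2r_0\int_Nb\wedge\om\,,
\]
up to an error $O(r^{2-4\ep})$ for some $\ep>0$. We can assume that $\ep\leq\frac18$.
\end{itemize}
The extended Hessian at $x$ is the direct sum of $D_b$ and a fixed first order elliptic operator, plus a term of order zero bounded by $C|\Psi|\leq Cr^{1/2}$. Removing this term changes the spectral flow by $O(r^{3/2})$, and the kernel of the Hessian has dimension $O(r^{3/2})$. Hence, for large~$n$, the spectral flow that defines the degree at $x_n$ is $\kappa S+O(r^{2-4\ep})$, with a universal constant $\kappa\neq0$.

If infinitely many $x_n$ are irreducible, this gives condition~(a). Otherwise $\om$ is exact, $\Psi=0$ and $S=r^2\cH$. The boundary-stable generators over a reducible critical point have degree at least this spectral flow, and the boundary-unstable ones at most this spectral flow, up to a fixed additive constant. With our choice of complex, we get in both cases
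\[
|k|\geq|\kappa\cH|\,r^2-Cr^{2-4\ep}\,.
\]
As $|\cH|$ is bounded below on~$Q$ and $|k|\geq1$, this gives condition~(b).

\subsubsection*{Step 3: the derivatives}

We claim that, for almost every~$p$, every solution $x$ with $\fa_p(x)=a(p)$ satisfies $\nabla a(p)=\pd_p\fa_p(x)$.

Any solution can be moved by an element of $\cG_0$ to the slice $\{d^*b=0\}$, which we complete in the Sobolev norm~$H^2$. The gradient of the restriction of $\fa_p$ to this slice is polynomial in $(p,x)$ and has Fredholm differential. By the Lyapunov--Schmidt reduction, its zero set is locally a real analytic subset of a finite-dimensional manifold. It is therefore a countable union of finite-dimensional submanifolds~$\mathcal Z_i$. On each of them, the function $(p,x)\mapsto\fa_p(x)$ has differential $\pd_p\fa_p(x)\cdot dp$.

By Sard's theorem, almost every $p$ is a regular value of all the projections $\mathcal Z_i\to\RR^3$. Near a regular point, the above function is the pullback of a smooth function of $p$ with gradient $\pd_p\fa_p(x)$. Countably many such local functions $\phi_l$ suffice to cover all the regular points. Since $a$ is locally Lipschitz, $\nabla a=\nabla\phi_l$ almost everywhere on $\{a=\phi_l\}$, and the claim follows.

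Finally, integrating by parts,
\[
\pd_r\fa_p=-\int_Nb\wedge\om_{s,\tau}\,,\qquad \pd_s\fa_p=-r\,\cE_\chi\,,\qquad \pd_\tau\fa_p=-r\,\cE\,.
\]
Applying the claim to the solution found in Step~2, we obtain the remaining identities in~\eqref{derivs}.\qed

\end{document}
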